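# Dimer long-range order in the Kitaev honeycomb model with large spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the isotropic Kitaev model on the honeycomb lattice with quantum spins of magnitude $\mathcal S$. In 2008, Baskaran, Sen and Shankar predicted that at large $\mathcal S$ zero-point motion selects, from an extensively degenerate family of classical ground states, three "star" patterns of dimers with a tripled unit cell. We prove this for every sufficiently large $\mathcal S$ and all temperatures up to a constant times $\mathcal S/\log\mathcal S$, zero included. Every periodic equilibrium state is a mixture of states close to one of the three patterns, so translation symmetry is spontaneously broken. We also confirm the predicted ground-state energy to order $\mathcal S$ and the predicted $\mathbb Z_2$ flux through the dimer-free hexagons. The proof replaces the spin-wave expansion, which diverges in this model, by an operator inequality that is sharp to order $\mathcal S$. This is combined with a chessboard estimate for triangular blocks, proved directly in the thermodynamic limit.

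## 1. Introduction

Orbital degrees of freedom in Mott insulators lead to spin Hamiltonians in which each edge couples a single component of the adjacent spins, the component depending on the edge [1]. Such interactions compete, and their classical ground states tend to form continuous families that no symmetry accounts for. Whether the system orders is then decided by fluctuations, a mechanism known as *order by disorder* [2, 3].

For thermal fluctuations there is a rigorous theory. Biskup, Chayes and Nussinov [4] proved long-range order in the classical 120-degree model, and Biskup and Kotecký [5] did so in the plaquette orbital model. By a theorem of Biskup, Chayes and Starr [6], such results extend to large quantum spins as long as thermal fluctuations dominate quantum ones. For interactions of size $\mathcal S^2$, this means temperatures $T\gg\mathcal S^{3/2}$.

The best known member of the class considered in [5], Kitaev's model [7], is not reached by this theory. According to Chandra, Ramola and Dhar [8], its classical version has no order by disorder at all. Any order should therefore be of quantum origin and set in at $T=O(\mathcal S)$, where comparison with the classical Gibbs measure gives no information.

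### 1.1 The spin-$\mathcal S$ Kitaev model

We view the honeycomb lattice as the dual of a triangular lattice. Sites are the unit triangles, and hexagons correspond to the vertices of the triangular lattice. Each edge $e$ has a type $\alpha(e)\in\{x,y,z\}$ determined by its direction, with $x,y,z$ in counterclockwise order about every site. Each site $r$ carries spin-$\mathcal S$ operators, with $[S^x_r,S^y_r]=\mathrm iS_r^z$ and cyclically, and $\sum_\alpha(S_r^\alpha)^2=\mathcal S(\mathcal S+1)$. The Hamiltonian is

$$
H:=-\sum_{e=rr'}S_r^{\alpha(e)}S_{r'}^{\alpha(e)}.\tag{1.1}
$$

The overall sign can be reversed by a periodic pattern of $\pi$-rotations of the spins, so the antiferromagnet is covered as well.

For $\mathcal S=\frac12$ the model is exactly solvable and its ground state is a spin liquid [7]. No solution is known for higher spin. Baskaran, Sen and Shankar [9] showed that local conservation laws preclude magnetic order for every $\mathcal S$. They also noted that each dimer covering yields classical ground states, with every spin along the axis of its dimer, and that these states are joined by flat valleys. Assuming that the dimer states are preferred, they found the spin-wave energy to be lowest for three *star* coverings. Rousochatzakis, Sizyuk and Perkins [10] supported this assumption by second-order perturbation theory and argued that a $\mathbb Z_2$ spin liquid forms on top of the frozen dimers. Valence-bond orders with a tripled unit cell were recently reported numerically for $\mathcal S=1,\frac32,2$ [11].

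As far as we know, symmetry breaking has not been proved for any $\mathcal S$. The expansion behind the prediction is itself singular: it has flat bands of zero modes, and its correction to the spin length diverges [9].

### 1.2 Goals and outline

Our aim is to prove the prediction at fixed large $\mathcal S$. The argument has three steps.

First, we bound the zero-point energy of *every* classical configuration from below by the trace of a polynomial of degree six in a local matrix. The bound is exact at the star patterns, and it survives quantization with an error $O(\sqrt{\mathcal S})$ per site.

Second, we prove a chessboard estimate. The model is reflection positive in three directions, but a rectangular torus has mirrors in only one of them, and the mirrors of the rhombic torus do not cut it in two. We get around this by using a new torus for each round of reflections.

Third, we convert the resulting free-energy bounds into Peierls bounds that are uniform down to $T=0$. This step is in the spirit of the exponential localization of Fröhlich and Lieb [12]. It applies to all periodic equilibrium states; for classical systems, extensions of chessboard arguments to all such states appear in [13, 14].

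The results are stated in Sect. 2. Sect. 3 treats the classical selection problem, Sect. 4 develops the quantum estimates, and Sect. 5 completes the proofs. Sect. 6 discusses what remains open.

## 2. Rigorous results

### 2.1 Ground states

Color the hexagons by $1,2,3$ so that adjacent hexagons have different colors. Give each edge the color $\operatorname{col}(e)$ that neither of its two hexagons has. Every site then lies on one edge and one hexagon of each color, and the six edges leaving a hexagon of color $k$ have color $k$. The edges of a given color form a dimer covering; these are the three star coverings.

Reflections in the lines of the triangular lattice preserve the coloring, while a unit translation permutes the colors cyclically. The color-preserving translations form a subgroup $\Gamma_0$ of index three. By a *torus* we mean a quotient of the lattice by a sublattice of $\Gamma_0$ with no nonzero vector shorter than twenty lattice spacings. Its number of sites is denoted by $N$.

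Write $S_{r,k}:=S_r^{\alpha(e)}$, where $e$ is the edge of color $k$ at $r$. For a configuration $\Omega=(\Omega_r)$ of unit vectors in $\mathbb R^3$, define $\Omega_{r,k}$ in the same way. For an edge $e=rr'$ of color $k$, with $r$ the upward-pointing triangle, set

$$
D_e:=S_{r,k}-S_{r',k},\qquad \nabla_e\Omega:=\Omega_{r,k}-\Omega_{r',k}.
$$

As in [5, Lemma 3.1], completing the squares on a torus gives

$$
H=\frac12\sum_eD_e^2-\frac N2\,\mathcal S(\mathcal S+1).\tag{2.1}
$$

The classical ground states are the configurations with $\nabla_e\Omega=0$ for all $e$. Such a configuration is a *star state of color $k$* if $\Omega_{r,k}=\pm1$ for all $r$. In a star state of color $k$, the *flux* through a hexagon of color $k$ is the product of its six signs $\Omega_{r,k}$.

The operators $D_e$ do not commute. Suppose that $e\ne e'$ meet at $r$ and that the third edge at $r$ has color $m$. Then $[D_e,D_{e'}]=\pm\mathrm iS_{r,m}$, with the plus sign when $e'$ follows $e$ counterclockwise about $r$. With the same sign, put

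$$
A_{ee'}(\Omega):=\pm\,\Omega_{r,m},\tag{2.2}
$$

and let all other entries of the real antisymmetric matrix $A$ be zero. Spin-wave theory replaces the commutators by the numbers $\mathrm i\mathcal SA_{ee'}$. The lowest energy of $\frac12\sum_eD_e^2$ then becomes $\frac{\mathcal S}4\operatorname{tr}|A|$. Our first result identifies the minimizers of this zero-point energy.

**Theorem 2.1.** *On every torus, $\operatorname{tr}|A(\Omega)|\ge2N/\sqrt3$ for all $\Omega$. Among the classical ground states, equality holds exactly for the star states with all fluxes equal to $+1$.*

The corresponding energy per site is

$$
E_\star:=-\frac12\mathcal S(\mathcal S+1)+\frac{\mathcal S}{2\sqrt3},\tag{2.3}
$$

the value proposed in [9]. It is correct despite the divergences of the expansion.

**Theorem 2.2.** *The ground-state energy per site of (1.1) in the thermodynamic limit is $E_\star+o(\mathcal S)$ as $\mathcal S\to\infty$.*

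### 2.2 Dimer order

For a self-adjoint matrix $X$, let $F(X):=-T\log\operatorname{Tr}\mathrm e^{-X/T}$. At $T=0$ this is understood as the lowest eigenvalue. Let $H_\Lambda$ be the sum (1.1) over the edges inside $\Lambda$, and let $f:=\lim F(H_\Lambda)/|\Lambda|$ along growing rhombi.

A state $\omega$ of the infinite system is *periodic* if it is invariant under a group of translations of finite index. A periodic state is an *equilibrium state* if

$$
\omega(H_\Lambda)-T\operatorname{Ent}(\omega_\Lambda)=f|\Lambda|+o(|\Lambda|),\tag{2.4}
$$

where $\operatorname{Ent}(\omega_\Lambda)$ is the von Neumann entropy of its restriction to $\Lambda$. These are the periodic KMS states for $T>0$ and the periodic ground states for $T=0$.

We use two standard facts [15, Sects. 4.3 and 6.2]. For each translation group $\Gamma$ of finite index, $\Gamma$-invariant equilibrium states exist, and each is a mixture of $\Gamma$-ergodic equilibrium states. Moreover, in a $\Gamma$-ergodic state, the averages of $\omega(X\,Y_x)$ over the translates $Y_x$ of $Y$, $x\in\Gamma$, converge to $\omega(X)\omega(Y)$.

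For an edge $e=rr'$ of color $k$, let $B_e:=\mathcal S^{-2}S_{r,k}S_{r',k}$. Our main result is the following.

**Theorem 2.3.** *For each $\delta\in(0,\frac12)$ there are $\mathcal S_0<\infty$ and $c>0$ such that the following holds whenever*

$$
\mathcal S\ge\mathcal S_0\qquad\text{and}\qquad0\le T\le\frac{c\,\mathcal S}{\log(2\mathcal S+1)}.\tag{2.5}
$$

*Let $\Gamma\subset\Gamma_0$ have finite index and let $\omega$ be a $\Gamma$-ergodic equilibrium state. Then there is a color $k$ such that, for all sites $r$, all edges $e$ and all hexagons $h$ of color $k$,*

$$
\omega\big(S_{r,k}^2\big)\ge(1-\delta)\mathcal S^2,\qquad\big|\omega(B_e)-1_{\{\operatorname{col}(e)=k\}}\big|\le\delta,\tag{2.6}
$$

$$
\omega\Big(\prod_{r\in h}S_{r,k}\Big)\ge(1-\delta)\mathcal S^6.\tag{2.7}
$$

*Each of the three colors occurs for some $\Gamma_0$-ergodic equilibrium state.*

Thus every periodic equilibrium state is a mixture of states that break translation symmetry. Inequality (2.7) is the flux constraint predicted in [9, 10]. In states that have the full translation symmetry, such as limits of torus Gibbs states, the order shows up in the correlations.

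**Theorem 2.4.** *The constants in (2.5) can be chosen so that every equilibrium state $\omega$ invariant under all lattice translations obeys*

$$
\Big|\omega(B_e)-\frac13\Big|\le\delta,\qquad\Big|\omega(B_eB_{e'})-\frac13\,1_{\{\operatorname{col}(e)=\operatorname{col}(e')\}}\Big|\le\delta\tag{2.8}
$$

*for all edges $e,e'$.*

The truncated energy correlations are therefore close to $\frac29$ or $-\frac19$ at all distances.

Finally, the isotropic point is a point of first-order transition. Multiply the terms of color 1 in (1.1) by $J$, and let $b(\omega)$ be the average of $\omega(B_e)$ over the edges of color 1.

**Theorem 2.5.** *Assume (2.5). Every periodic equilibrium state $\omega$ at coupling $J$ has $b(\omega)\ge1-\delta$ if $J>1$, and $b(\omega)\le\delta$ if $J<1$. The free energy is not differentiable in $J$ at $J=1$.*

## 3. Ground states

This section deals with classical configurations on a torus. Throughout the paper, $C$ denotes finite constants that do not depend on $\mathcal S$, $T$ or the volume.

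Put $p_{r,k}:=\Omega_{r,k}^2$, so that $\sum_kp_{r,k}=1$. Consider a hexagon $h$ with sites $r_1,\dots,r_6$ in cyclic order, and let $\xi_j:=\Omega_{r_j,\operatorname{col}(h)}$, with indices taken modulo 6. We measure the deviation from the minimizers in Theorem 2.1 by the polynomial

$$
w_h:=\sum_{e=rr'\subset h}\Big(1-\sum_lp_{r,l}\,p_{r',l}+(\nabla_e\Omega)^2\Big)+\sum_{j=1}^3\big(\xi_j\xi_{j+1}\xi_{j+2}-\xi_{j+3}\xi_{j+4}\xi_{j+5}\big)^2.\tag{3.1}
$$

All summands are nonnegative. The family $(w_h)$ is covariant under lattice translations. It is also covariant under the substitution $\Omega_{r,k}\mapsto\Omega_{\rho r,k}$, where $\rho$ is the reflection in any line of the triangular lattice.

**Lemma 3.1.** *Let $0<\eta<\frac13$ and $w_h<\eta$. Then there is a unique color $\kappa(h)$ with $p_{r,\kappa(h)}>1-\eta$ for all $r\in h$. For every edge $rr'\subset h$ of color $k$,*

$$
\big|\Omega_{r,k}\Omega_{r',k}-1_{\{k=\kappa(h)\}}\big|\le2\eta .
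$$

*If $\operatorname{col}(h)=\kappa(h)$, then $\xi_1\cdots\xi_6\ge1-4\eta$.*

*Proof.* For each edge $rr'$ of $h$ we have $\sum_lp_{r,l}p_{r',l}>1-\eta$. Hence each site has a color of weight exceeding $1-\eta$. If these colors differed at $r$ and $r'$, the sum would be less than $2\eta<1-\eta$. This defines $\kappa(h)$.

For $k\ne\kappa(h)$ we have $|\Omega_{r,k}\Omega_{r',k}|<\eta$. The other two bounds follow from $2ab=a^2+b^2-(a-b)^2$, applied to $(a,b)=(\Omega_{r,k},\Omega_{r',k})$ and to $(a,b)=(\xi_1\xi_2\xi_3,\xi_4\xi_5\xi_6)$. $\square$

Lower bounds on a trace norm by the second and fourth moments are familiar from the theory of graph energy [16]. Here such a bound happens to be exact, and a sixth-order correction makes it stable. Let $Y:=\mathrm iA$, a Hermitian matrix, and define

$$
\varphi(x):=\frac{x(9-x^2)}{6\sqrt3}+\frac{x(x^2-3)^2}{100},\qquad Z(\Omega):=\operatorname{tr}\big(Y\varphi(Y)\big).\tag{3.2}
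$$

**Proposition 3.2.** *For every $\Omega$ we have $\|\varphi(Y)\|\le1$ and $\operatorname{tr}|A|\ge Z\ge2N/\sqrt3$. Moreover, there is an absolute constant $c_1>0$ such that*

$$
Z\ge\frac{2N}{\sqrt3}+c_1\sum_hw_h-\sum_e(\nabla_e\Omega)^2.\tag{3.3}
$$

*Proof.* The matrix $A$ is a sum of $3\times3$ blocks, one for each site. Each block is the cross product with a unit vector and so has norm one. Each edge belongs to two blocks, and therefore $\|Y\|\le2$.

On $[0,2]$ we have $\varphi\ge0$ and

$$
1-\varphi(x)=(x-\sqrt3)^2\Big(\frac{x+2\sqrt3}{6\sqrt3}-\frac{x(x+\sqrt3)^2}{100}\Big)\ge0,
$$

since the first fraction is at least $\frac13$ and the second is less than $0.28$. As $\varphi$ is odd, $\|\varphi(Y)\|\le1$, and so $Z\le\operatorname{tr}|A|$.

Next we compute the moments. Each site contributes 2 to $\sum A_{ee'}^2$, so $\operatorname{tr}Y^2=2N$. The adjacency graph of the edges is the kagome lattice, which has no cycles of length four. Counting closed walks gives

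$$
\operatorname{tr}Y^4=2\sum_e\Big(\sum_{e'}A_{ee'}^2\Big)^2-\sum_{e,e'}A_{ee'}^4.
$$

For $e=rr'$ of color $k$, abbreviate $p:=p_{r,k}$ and $p':=p_{r',k}$, and set

$$
u_e:=p(1-p')+p'(1-p)\ge0.
$$

Then $\sum_{e'}A_{ee'}^2=2-p-p'$ and $\sum_{e,e'}A^4_{ee'}=2\sum_e(p^2+p'^2)$. There are $3N/2$ edges and $\sum_e(p+p')=N$. Hence

$$
\operatorname{tr}Y^4=\sum_e\big(8-8(p+p')+4pp'\big)=6N-2\sum_eu_e.
$$

Since $Y^3-3Y=-\mathrm i(A^3+3A)$, we obtain the identity

$$
Z=\frac{2N}{\sqrt3}+\frac1{3\sqrt3}\sum_eu_e+\frac1{100}\sum_{e,e'}\big(A^3+3A\big)_{ee'}^2.\tag{3.4}
$$

This gives $Z\ge2N/\sqrt3$. To prove (3.3), we bound each term of (3.1), other than the gradients, by nearby terms of the two sums in (3.4).

*The flux terms.* Let $e$ and $e'$ be opposite edges of a hexagon, say $e=r_6r_1$ and $e'=r_3r_4$. Then $A_{ee'}=0$, and exactly two walks of three steps join $e$ to $e'$. They go around the hexagon in opposite senses, so the signs in (2.2) are opposite at each of their three steps. Thus

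$$
(A^3+3A)_{ee'}=\pm(\xi_1\xi_2\xi_3-\xi_4\xi_5\xi_6).
$$

*The edge terms.* Let $e=rr'$ have color $k$, and let $l,m$ be the other two colors. Then

$$
1-\sum_jp_{r,j}p_{r',j}=u_e+p_{r,l}\,p_{r',m}+p_{r,m}\,p_{r',l}.\tag{3.5}
$$

By symmetry it suffices to bound $p_{r,l}p_{r',m}$. Let $e_1$ be the edge of color $m$ at $r$, let $e_3=r'r''$ be the edge of color $l$ at $r'$, and let $e_4$ be either of the other two edges at $r''$.

The path $e_1,e,e_3,e_4$ uses all three colors, so it does not lie on a hexagon. Since the honeycomb lattice has no shorter cycles, this path is the only walk of three steps from $e_1$ to $e_4$, and $A_{e_1e_4}=0$. Summing over the two choices of $e_4$ gives

$$
\sum_{e_4}(A^3+3A)^2_{e_1e_4}=p_{r,l}\,p_{r',m}\,(1-p_{r'',l}).
$$

The remaining part of $p_{r,l}p_{r',m}$ satisfies

$$
p_{r,l}\,p_{r',m}\,p_{r'',l}\le(1-p_{r',l})\,p_{r'',l}\le u_{e_3}.
$$

Each term of (3.4) is used a bounded number of times. Therefore $\sum_hw_h\le C(Z-2N/\sqrt3)+2\sum_e(\nabla_e\Omega)^2$, which implies (3.3). $\square$

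*Proof of Theorem 2.1.* The inequality is part of Proposition 3.2. If a classical ground state attains it, then (3.3) forces $w_h=0$ for all $h$. Adjacent hexagons share sites, so Lemma 3.1 with $\eta\downarrow0$ shows that $\Omega$ is a star state with all fluxes $+1$.

Conversely, in such a state $A$ is the direct sum of a zero matrix and of one $6\times6$ block for each of the $N/6$ hexagons of the relevant color. After conjugation by a diagonal matrix of signs, each block is the difference of the cyclic shift and its inverse. Its eigenvalues are $2\mathrm i\sin(\pi j/3)$, $j=1,\dots,6$, so its trace norm is $4\sqrt3$. The total is $2N/\sqrt3$. $\square$

## 4. Technical ingredients

### 4.1 Coherent states

Let $|\Omega_r\rangle$ be the unit eigenvector of $\sum_k\Omega_{r,k}S_{r,k}$ with eigenvalue $\mathcal S$, and let $|\Omega\rangle$ be the tensor product of these vectors. For a bounded function $g$ of the spins in a finite set $\Lambda$, define

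$$
Q(g):=\Big(\frac{2\mathcal S+1}{4\pi}\Big)^{|\Lambda|}\int g(\Omega)\,|\Omega\rangle\langle\Omega|\,\mathrm d\Omega .
$$

We use three properties of this map.

**(Q1)** $Q(1)=1$, and $g\ge0$ implies $Q(g)\ge0$. If $g$ and $g'$ depend on disjoint sets of sites, then $Q(gg')=Q(g)Q(g')$.

**(Q2)** $S_{r,k}=(\mathcal S+1)Q(\Omega_{r,k})$. For a polynomial $g$, we have $[S_{r,k},Q(g)]=\mathrm iQ(\tilde g)$, where the polynomial $\tilde g$ is the derivative of $g$ along a rotation of $\Omega_r$ and does not depend on $\mathcal S$.

**(Q3)** For fixed polynomials $g,g'$, we have $\|Q(g)Q(g')-Q(gg')\|=O(1/\mathcal S)$.

The first two are the standard formulas and the rotation covariance of coherent states [17]. For the third, write $Q(g)=V^*gV$, where $V$ is the isometry sending $\psi$ to a multiple of the function $\Omega\mapsto\langle\Omega|\psi\rangle$. With $\Pi:=VV^*$,

$$
Q(gg')-Q(g)Q(g')=V^*[\Pi,g](1-\Pi)[g',\Pi]V.
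$$

The kernel of $\Pi$ has modulus $\prod_r\frac{2\mathcal S+1}{4\pi}\cos^{2\mathcal S}(\theta_r/2)$, where $\theta_r$ is the angle between its two arguments at $r$. Since $g$ and $g'$ are Lipschitz, the Schur test bounds each commutator by $O(\mathcal S^{-1/2})$.

By (Q1), each state $\omega$ of the infinite system defines a probability measure $\mathbb P_\omega$ on classical configurations through $\mathbb E_\omega(g):=\omega(Q(g))$. We abbreviate $\hat w_h:=Q(w_h)\ge0$.

### 4.2 Energy estimates

We now turn Proposition 3.2 into an operator inequality.

**Proposition 4.1.** *There is $c_0>0$ such that, on every torus and for all $\mathcal S\ge1$,*

$$
H\ge N\big(E_\star-C\sqrt{\mathcal S}\big)+c_0\,\mathcal S\sum_h\hat w_h.\tag{4.1}
$$

*Proof.* Since $\varphi$ is odd, $\varphi(Y)=\mathrm iR$ with $R$ real and antisymmetric. The entries of $R$ are local polynomials, of finitely many kinds up to translation, and each row has boundedly many nonzero entries. Put $\hat R_{ee'}:=Q(R_{ee'})$.

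For each $\Omega$ the matrix $1+\mathrm iR(\Omega)$ is nonnegative. Evaluate it on the vector with components $\langle\Omega|D_e\psi\rangle$ and integrate over $\Omega$. Since $\psi$ is arbitrary, this gives

$$
\sum_eD_e^2\ge-\mathrm i\sum_{e,e'}D_e\hat R_{ee'}D_{e'}.\tag{4.2}
$$

Now move $\hat R_{ee'}$ to the right. By its antisymmetry, and because $[D_e,D_{e'}]=\mathrm i(\mathcal S+1)Q(A_{ee'})$, the right-hand side equals

$$
\frac{\mathcal S+1}2\sum_{e,e'}Q(A_{ee'})\hat R_{ee'}+\sum_eD_eM_e,\qquad M_e:=-\mathrm i\sum_{e'}[\hat R_{ee'},D_{e'}].
$$

We have $\sum_{e,e'}A_{ee'}R_{ee'}=Z$. By (Q3), the first term thus differs from $\frac{\mathcal S+1}2Q(Z)$ by at most $CN$ in norm. By (Q2), $\|M_e\|\le C$, and so for unit vectors $\psi$,

$$
|\langle\psi,D_eM_e\psi\rangle|\le\mathcal S^{-1/2}\|D_e\psi\|^2+C\sqrt{\mathcal S}.
$$

As $Q(Z)\ge0$, we conclude that

$$
\big(1+\mathcal S^{-1/2}\big)\sum_eD_e^2\ge\frac{\mathcal S}2\,Q(Z)-C\sqrt{\mathcal S}\,N.
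$$

Insert (3.3), and use the bound $Q((\nabla_e\Omega)^2)\le\mathcal S^{-2}D_e^2+C/\mathcal S$, which follows from (Q2) and (Q3). The result is

$$
\big(1+2\mathcal S^{-1/2}\big)\sum_eD_e^2\ge\frac{\mathcal SN}{\sqrt3}+\frac{c_1\mathcal S}2\sum_h\hat w_h-C\sqrt{\mathcal S}\,N.
$$

Dividing by the prefactor and using (2.1) gives (4.1) with $c_0:=c_1/12$. $\square$

The matching upper bound comes from a product of squeezed states.

**Lemma 4.2.** *The ground-state energy per site is at most $E_\star+o(\mathcal S)$.*

*Proof.* At each site, identify the eigenvector of $S_{r,1}$ with eigenvalue $\mathcal S-n$ with the $n$-th level of a harmonic oscillator. With the usual choice of phases, $\mathcal S^{-1/2}S_{r,2}$ and $\mathcal S^{-1/2}S_{r,3}$ converge on each fixed level to a canonical pair of oscillator operators, up to a sign.

The hexagons of color 1 partition the sites. Fix a unit vector $\psi$ of six oscillators that involves finitely many levels, and place a copy of it on each of these hexagons. For an edge of color 1, $D_e$ is a difference of two level numbers, so the expectation of $D_e^2$ does not depend on $\mathcal S$.

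For the six edges of a hexagon of color 1, $\mathcal S^{-1/2}D_e\psi$ converges to $d_e\psi$, where the $d_e$ are real linear forms in the canonical operators. Their commutator matrix is $\mathrm i$ times the $6\times6$ block from the proof of Theorem 2.1. An orthogonal change of the $d_e$ brings this block to its normal form, and

$$
\frac12\sum_ed_e^2=\frac{\sqrt3}2\big(\mathsf x_1^2+\mathsf p_1^2+\mathsf x_2^2+\mathsf p_2^2\big)+\frac12\big(\mathsf z_1^2+\mathsf z_2^2\big).
$$

Here $(\mathsf x_j,\mathsf p_j)$ are two independent canonical pairs. The linear forms $\mathsf z_1,\mathsf z_2$ commute with these pairs and with each other, so they can be made simultaneously as small as we wish by squeezing. The infimum of the quadratic form is therefore $\sqrt3$. It can be approached by vectors with finitely many levels, since these are dense in Schwartz space.

There is one hexagon of color 1 for every six sites, and $\sqrt3/6=1/(2\sqrt3)$. The claim follows from (2.1) by letting $\mathcal S\to\infty$ and then optimizing over $\psi$. $\square$

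### 4.3 Chessboard estimates

Let $\mathcal T$ be a tiling of the plane by triangles of side three whose sides lie on lines of the triangular lattice. We call these triangles *blocks*. A block $t$ contains nine sites, six of which form a central hexagon $h(t)$. There are nine such tilings, and each hexagon is central in some block of one of them.

For $\lambda,\varepsilon>0$ and $U\subset\mathcal T$, consider

$$
H^U:=H-\lambda\sum_{t\in U}\big(\hat w_{h(t)}-\varepsilon\big).\tag{4.3}
$$

For periodic $U$, let $f(U)$ be the free energy per site of $H^U$; thus $f(\varnothing)=f$. Since $|F(X)-F(X')|\le\|X-X'\|$, this limit exists and is the same for growing tori and growing rhombi.

Let $\Lambda_L$ be a rhombus made of $2L^2$ blocks. Any set $U$ of blocks in $\Lambda_L$ has a periodic extension $U^{\rm per}$. Removing the edges between the translates of $\Lambda_L$ shows that

$$
F\big(H^U_{\Lambda_L}\big)\ge|\Lambda_L|\,f(U^{\rm per})-C'L.\tag{4.4}
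$$

Here and below, $C'$ may depend on $\mathcal S,T,\lambda,\varepsilon$, but not on $L$ or $U$.

**Proposition 4.3 (Chessboard estimate).** *For all $T\ge0$ and all periodic $U\subset\mathcal T$,*

$$
f(U)\ge\min\{f(\varnothing),f(\mathcal T)\}.
$$

*Proof.* Choose affine functions $x_1,x_2,x_3$ on the plane, with sum zero, such that the lines of $\mathcal T$ are the sets $\{x_i=n\}$, $n\in\mathbb Z$. For a block $t$, let $n_i(t)$ be the integer part of $x_i$ inside $t$. Then $n_1+n_2+n_3\in\{-1,-2\}$. Put

$$
m_1:=n_2-n_3,\qquad m_2:=n_3-n_1,\qquad m_3:=n_1-n_2.
$$

For each $i$, the map $t\mapsto(n_i,m_i)$ is a bijection of $\mathcal T$ onto $\mathbb Z^2$. The coordinate $n_i$ labels the strips in direction $i$, and $m_i$ is an affine function of the centroid that measures position along a strip. The reflection in $\{x_i=j\}$ acts by $(n_i,m_i)\mapsto(2j-1-n_i,m_i)$. We may thus regard $U$ as an array of zeros and ones whose rows are the strips in direction $i$.

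*Step 1: Reflection positivity.* Fix $i$, and consider the rectangular torus on which $n_i$ and $m_i$ are taken modulo a large even number $M$. The lines $\{x_i=j\}$ and $\{x_i=j+M/2\}$ cut it into two halves, which are exchanged by the reflection $\rho$.

This reflection preserves colors and reverses orientation. Hence the matrices $S_{\rho r,k}$, $k=1,2,3$, obey the same commutation relations as the complex conjugates $\overline{S_{r,k}}$. By irreducibility, we can choose bases in the second half so that $S_{\rho r,k}=\overline{S_{r,k}}$. Then the projection onto a coherent state is carried to the complex conjugate of the projection with the same components $\Omega_{r,k}$. Consequently $\hat w_{\rho h}=\overline{\hat w_h}$.

No block is cut by the two lines, and each edge that crosses them joins a site to its mirror image. Therefore

$$
H^U=X_+\otimes1+1\otimes\overline{X_-}-\sum_aG_a\otimes\overline{G_a}.
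$$

Here the $G_a$ are the spin components on the crossing edges, and $X_\pm$ depend only on the parts of $U$ in the respective halves.

We now argue as in [18, 19]. For $T>0$, the Trotter formula represents $\operatorname{Tr}\mathrm e^{-H^U/T}$ as the limit, as $n\to\infty$, of

$$
\operatorname{Tr}\Big[\Big(\big(\mathrm e^{-X_+/nT}\otimes\overline{\mathrm e^{-X_-/nT}}\big)\Big(1+\frac1{nT}\sum_aG_a\otimes\overline{G_a}\Big)\Big)^n\Big].
$$

Expanding the product gives a sum of the form $\sum_\nu a_\nu(X_+)\overline{a_\nu(X_-)}$. The Cauchy–Schwarz inequality yields

$$
F(H^U)\ge\tfrac12F(H^{U_+})+\tfrac12F(H^{U_-}),\tag{4.5}
$$

where $U_\pm$ are the symmetric arrays that agree with $U$ on the respective halves. The case $T=0$ follows by taking a limit.

*Step 2: One direction.* Let $U$ be periodic and let $M$ be a multiple of its periods. Consider all arrays on the torus each of whose rows is some row of $U$. Among those that minimize $F$, choose one with the longest cyclic run of identical consecutive rows, and call its length $\ell$.

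Suppose that $\ell<M$, and reflect at an end of the run. By (4.5), both reflected arrays are again minimizers. One of them has a run of length at least $\min\{2\ell,M\}>\ell$, a contradiction. So some minimizer has all rows equal.

Since $U$ has finitely many distinct rows, we may let $M\to\infty$ along a subsequence on which the same row is selected. This proves that, for some row $a\colon\mathbb Z\to\{0,1\}$ of $U$ in direction $i$,

$$
f(U)\ge f(U'),\qquad U':=\{t\colon a(m_i(t))=1\}.\tag{4.6}
$$

The set $U'$ is again periodic.

*Step 3: Changing direction.* Suppose that $U'$ has the form (4.6) with $i=1$. On the strip $\{n_2=n\}$ we have $2n_3=m_2+n_1+n_3$, with $n_1+n_3\in\{-n-1,-n-2\}$. Hence on this strip

$$
m_1=n-\Big\lfloor\frac{m_2-n-1}2\Big\rfloor.
$$

Every row of $U'$ in direction 2 is therefore obtained from $a$ by a shift, a reversal, and the *doubling of each entry*. The same holds after a cyclic permutation of the directions.

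Apply (4.6) repeatedly, in the directions $1,2,3,1,\dots$. After $j+1$ applications we have $f(U)\ge f(U_j)$, where $U_j$ is defined by a sequence all of whose maximal runs have length at least $2^j$. So the plane is divided into parallel bands of width at least a constant times $2^j$, and on each band $U_j$ coincides with $\varnothing$ or with $\mathcal T$.

Cut the plane into translates of $\Lambda_L$. All but a fraction $CL2^{-j}$ of them lie within a single band, and (4.4) applies to these with $U^{\rm per}\in\{\varnothing,\mathcal T\}$. The others have free energy at least $-C'L^2$. Thus

$$
f(U)\ge\min\{f(\varnothing),f(\mathcal T)\}-C'\big(L^{-1}+L2^{-j}\big).
$$

Let $j\to\infty$ and then $L\to\infty$. $\square$

We now fix $\lambda:=c_0\mathcal S$, with $c_0$ from Proposition 4.1.

**Corollary 4.4.** *For each $\varepsilon>0$, if $\mathcal S$ is large enough and $T\log(2\mathcal S+1)\le\lambda\varepsilon/18$, then*

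$$
F\big(H^U_{\Lambda_L}\big)\ge f|\Lambda_L|-C'L\tag{4.7}
$$

*for all $L$ and all sets $U$ of blocks in $\Lambda_L$.*

*Proof.* There is one block for every nine sites, and the entropy per site is at most $\log(2\mathcal S+1)$. So Proposition 4.1 gives

$$
f(\mathcal T)\ge E_\star-C\sqrt{\mathcal S}+\frac{\lambda\varepsilon}9-T\log(2\mathcal S+1)\ge E_\star-C\sqrt{\mathcal S}+\frac{c_0\varepsilon}{18}\,\mathcal S.
$$

By Lemma 4.2, $f(\varnothing)\le E_\star+o(\mathcal S)$. Hence $f(\mathcal T)\ge f(\varnothing)=f$ for large $\mathcal S$. Now apply Proposition 4.3 and (4.4). $\square$

### 4.4 Good and bad events

Fix $\eta\in(0,\frac13)$. We call a hexagon $h$ *good* if $w_h(\Omega)<\eta$, and *bad* otherwise. The aim of this subsection is the following Peierls bound.

**Proposition 4.5.** *For each $\eta\in(0,\frac13)$ and $\zeta\in(0,1)$ there are $\mathcal S_0$ and $c>0$ such that, under (2.5), every periodic equilibrium state $\omega$ satisfies*

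$$
\mathbb P_\omega(\text{all hexagons in }\mathcal H\text{ are bad})\le\zeta^{|\mathcal H|}\tag{4.8}
$$

*for every finite set $\mathcal H$ of hexagons.*

Let $\|\cdot\|_q$ denote the Schatten norm. We use the Golden–Thompson inequality in the following form [20, 21]: for Hermitian matrices $X,W$ and $1\le q\le\infty$,

$$
\big\|\mathrm e^{W-X}\big\|_q\le\big\|\mathrm e^{-X/2}\mathrm e^W\mathrm e^{-X/2}\big\|_q.\tag{4.9}
$$

We also need a converse, whose error involves only commutators of order two and higher.

**Lemma 4.6.** *Let $X,K$ be Hermitian, let $1\le q\le\infty$, and put*

$$
\gamma:=\sup_{0\le s\le1}\big\|\cosh\big(\tfrac s2\operatorname{ad}_K\big)X-X\big\|.
$$

*Then $\|\mathrm e^{-X/2}\mathrm e^K\mathrm e^{-X/2}\|_q\le\mathrm e^\gamma\|\mathrm e^{K-X}\|_q$.*

*Proof.* The matrix $G(s):=\mathrm e^{sK/2}\mathrm e^{-sX/2}$ solves

$$
G'(s)=\tfrac12\big(K-\mathrm e^{sK/2}X\mathrm e^{-sK/2}\big)G(s).
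$$

Write the coefficient as $P(s)+\mathrm iP'(s)$ with $P(s),P'(s)$ Hermitian. Then

$$
P(s)=\tfrac12\big(K-\cosh(\tfrac s2\operatorname{ad}_K)X\big)\le\tfrac12(K-X+\gamma).
$$

Now $G(1)$ is the limit, as $n\to\infty$, of the ordered product of the factors $\mathrm e^{P(j/n)/n}\mathrm e^{\mathrm iP'(j/n)/n}$, $j=1,\dots,n$. Apply Hölder's inequality with exponent $2qn$ for each factor; the unitaries drop out. By the monotonicity of eigenvalues,

$$
\|G(1)\|_{2q}\le\sup_s\big\|\mathrm e^{P(s)}\big\|_{2q}\le\mathrm e^{\gamma/2}\big\|\mathrm e^{(K-X)/2}\big\|_{2q}.
$$

Squaring proves the claim. $\square$

*Proof of Proposition 4.5.* Put $\varepsilon:=\eta/2$ and $c:=c_0\varepsilon/18$. Choose $\mu\ge1$ so large that $2\mathrm e^{1-\mu\eta/2}\le\zeta^9$, and set

$$
\tau:=\frac\mu\lambda=\frac{\mu}{c_0\mathcal S},\qquad q:=\frac1{\tau T},
$$

with $q=\infty$ at $T=0$. Under (2.5), $q\ge1$ once $\mathcal S_0$ is large. For every Hermitian $X$,

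$$
\log\big\|\mathrm e^{-\tau X}\big\|_q=-\tau F(X).\tag{4.10}
$$

Fix one of the nine tilings and write $\Lambda:=\Lambda_L$. For a finite set $U$ of blocks, let

$$
I_U:=\prod_{t\in U}Q\big(1_{\{h(t)\text{ is bad}\}}\big).
$$

*Step 1: A bound on $I_U$.* By (Q3) and the power series of the exponential, $\|Q(\mathrm e^{\mu w_h})-\mathrm e^{\mu\hat w_h}\|\to0$ as $\mathcal S\to\infty$. Since $\mathrm e^{\mu\hat w_h}\ge1$, for large $\mathcal S$ we have

$$
Q\big(1_{\{w_h\ge\eta\}}\big)\le\mathrm e^{-\mu\eta}Q(\mathrm e^{\mu w_h})\le2\mathrm e^{-\mu\eta}\mathrm e^{\mu\hat w_h}.
$$

The hexagons $h(t)$ are disjoint, so these inequalities can be multiplied:

$$
I_U\le\big(2\mathrm e^{-\mu\eta}\big)^{|U|}\mathrm e^K,\qquad K:=\mu\sum_{t\in U}\hat w_{h(t)}.\tag{4.11}
$$

*Step 2: The commutators.* Consider one term $S_{r,k}S_{r',k}$ of $H_\Lambda$. At most two summands of $K$ contribute to its repeated commutators with $K$. By (Q2), its commutator with $\hat w_h$ has the form $\mathrm iQ(g)S_{r',k}+\mathrm iS_{r,k}Q(g')$ with fixed polynomials $g,g'$.

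Commute this once more with some $\hat w_{h'}$. The commutators of $\hat w_{h'}$ with $Q(g)$ and $Q(g')$ are $O(1/\mathcal S)$ by (Q3), and those with the spins are $O(1)$ by (Q2). So the double commutator is bounded *uniformly in $\mathcal S$*. Each further commutator with $K$ costs a factor of at most $C\mu$. Thus

$$
\big\|\operatorname{ad}_K^n(S_{r,k}S_{r',k})\big\|\le(C\mu)^n,\qquad n\ge2.
$$

At most $12|U|$ edges touch the hexagons involved. For $X=\tau H_\Lambda$, the constant in Lemma 4.6 therefore satisfies $\gamma\le12\tau\mathrm e^{C\mu}|U|$. As $\tau=O(1/\mathcal S)$, this is at most $|U|$ once $\mathcal S_0$ is large.

By our choice of $\tau$, we have $K-\tau H_\Lambda=-\tau H^U_\Lambda+\mu\varepsilon|U|$. Combining (4.11), Lemma 4.6, (4.10) and Corollary 4.4, we obtain

$$
\big\|\mathrm e^{-\tau H_\Lambda/2}\,I_U\,\mathrm e^{-\tau H_\Lambda/2}\big\|_q\le\zeta^{9|U|}\,\mathrm e^{-\tau f|\Lambda|+\tau C'L}\tag{4.12}
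$$

for every set $U$ of blocks in $\Lambda$, including the empty set.

*Step 3: Passing to $\omega$.* The boundary term in (4.12) is too large for a single set of blocks, so we use a positive density of copies. Fix a finite set $U_0$ of blocks. Choose a lattice of translations that preserve both $\omega$ and the tiling, so sparse that the translates of $U_0$ are disjoint. Let $U_1,\dots,U_n$ be the translates contained in $\Lambda$. Then $n/|\Lambda|$ has a positive limit as $L\to\infty$.

For $s>0$, put $W:=\sum_{j=1}^n\log(1+sI_{U_j})$. The terms act on disjoint sets of sites, so

$$
\mathrm e^W=\sum_{\mathcal J\subset\{1,\dots,n\}}s^{|\mathcal J|}\,I_{\bigcup_{j\in\mathcal J}U_j}.
$$

By (4.9), the triangle inequality and (4.12),

$$
\log\big\|\mathrm e^{W-\tau H_\Lambda}\big\|_q\le n\log\big(1+s\zeta^{9|U_0|}\big)-\tau f|\Lambda|+\tau C'L.\tag{4.13}
$$

On the other hand, the Gibbs variational principle for $H_\Lambda-W/\tau$, together with (4.10) and (2.4), gives

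$$
\log\big\|\mathrm e^{W-\tau H_\Lambda}\big\|_q\ge\omega(W)-\tau\big(\omega(H_\Lambda)-T\operatorname{Ent}(\omega_\Lambda)\big)=\omega(W)-\tau f|\Lambda|-o(|\Lambda|).
$$

By periodicity, $\omega(W)=n\,\omega(\log(1+sI_{U_0}))$. Compare the two bounds, divide by $n$, and let $L\to\infty$:

$$
\omega\big(\log(1+sI_{U_0})\big)\le\log\big(1+s\zeta^{9|U_0|}\big).
$$

Dividing by $s$ and letting $s\downarrow0$ yields $\omega(I_{U_0})\le\zeta^{9|U_0|}$.

Finally, one of the nine tilings has at least $|\mathcal H|/9$ of the hexagons in $\mathcal H$ as central hexagons. Taking the corresponding blocks for $U_0$ proves (4.8). $\square$

## 5. Proofs of main results

*Proof of Theorem 2.2.* The lower bound is Proposition 4.1, since $\hat w_h\ge0$. The upper bound is Lemma 4.2. $\square$

For the remaining theorems, let $\eta$ and $\zeta<\frac1{12}$ be small, and assume (2.5) with the constants of Proposition 4.5.

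**Lemma 5.1.** *Let $\omega$ be a periodic equilibrium state. Then $\mathbb P_\omega$-almost surely the good hexagons have a unique infinite connected component $\mathcal C$, and $\kappa(h)$ takes a single value $\kappa$ on $\mathcal C$. For every hexagon $h$, we have $\mathbb P_\omega(h\notin\mathcal C)\le C\zeta$.*

*Proof.* The hexagons are the vertices of a triangular lattice, on which we run the Peierls argument. At most $6^n$ self-avoiding paths of $n$ steps start at a given hexagon, and at most $n6^n$ circuits of length $n$ surround it.

By (4.8), there is almost surely no infinite path of bad hexagons. Two distinct infinite good components would be separated by such a path, so there is at most one. If $h$ does not belong to an infinite good component, then $h$ is bad or is surrounded by a bad circuit. The probability of this is at most

$$
\zeta+\sum_{n\ge6}n(6\zeta)^n\le C\zeta.
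$$

By the Borel–Cantelli lemma, only finitely many bad circuits surround $h$. As all bad components are finite, an infinite good component exists almost surely. Adjacent hexagons share sites, so by Lemma 3.1 they have the same value of $\kappa(h)$ whenever both are good. $\square$

*Proofs of Theorems 2.3 and 2.4.* The observables in question are $\mathcal S^{-2}S_{r,k}^2$, $B_e$, $B_eB_{e'}$ and $\mathcal S^{-6}\prod_{r\in h}S_{r,k}$. By (Q2) and (Q3), each of them differs by $O(1/\mathcal S)$ in norm from $Q(g)$, where $g$ is the corresponding monomial in $\Omega$. The error is uniform in the positions.

Each such $g$ is supported on at most two hexagons. When these belong to $\mathcal C$, Lemma 3.1 determines $g$ to within $C\eta$ in terms of $\kappa$. Put $\pi_k:=\mathbb P_\omega(\kappa=k)$ and $\Delta:=C(\eta+\zeta+1/\mathcal S)$. For every periodic equilibrium state, Lemma 5.1 gives

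$$
\big|\mathcal S^{-2}\omega(S_{r,k}^2)-\pi_k\big|\le\Delta,\qquad\big|\omega(B_e)-\pi_{\operatorname{col}(e)}\big|\le\Delta,\tag{5.1}
$$

$$
\big|\omega(B_eB_{e'})-\pi_{\operatorname{col}(e)}1_{\{\operatorname{col}(e)=\operatorname{col}(e')\}}\big|\le\Delta,\tag{5.2}
$$

and, for hexagons $h$ of color $k$,

$$
\Big|\mathcal S^{-6}\omega\Big(\prod_{r\in h}S_{r,k}\Big)-\pi_k\Big|\le\Delta.\tag{5.3}
$$

Choose $\eta$ and $\zeta$, and then $\mathcal S_0$, so that $\Delta\le\delta$.

Suppose that $\omega$ is $\Gamma$-ergodic with $\Gamma\subset\Gamma_0$. By (Q1), the averaged clustering of $\omega$ passes to bounded local functions under $\mathbb P_\omega$. So $\mathbb P_\omega$ is $\Gamma$-ergodic. The random color $\kappa$ is $\Gamma$-invariant and hence almost surely constant. Thus $\pi_k=1$ for some $k$, and (5.1) and (5.3) become (2.6) and (2.7).

A $\Gamma_0$-ergodic equilibrium state exists. Its images under powers of a unit translation are again such states, and they carry all three colors. This proves Theorem 2.3.

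If $\omega$ is invariant under all translations, then so is $\mathbb P_\omega$. A unit translation permutes the values of $\kappa$ cyclically, so $\pi_1=\pi_2=\pi_3=\frac13$. Now (5.1) and (5.2) give Theorem 2.4. $\square$

*Proof of Theorem 2.5.* Let $f_J$ be the free energy at coupling $J$. Let $\omega_1$ and $\omega_J$ be periodic equilibrium states at couplings $1$ and $J$. There is one edge of color 1 for every two sites. Using each state as a trial state at the other coupling gives

$$
-\tfrac12(J-1)\,\mathcal S^2\,b(\omega_J)\le f_J-f_1\le-\tfrac12(J-1)\,\mathcal S^2\,b(\omega_1).\tag{5.4}
$$

For $J>1$, take for $\omega_1$ a state of color 1 from Theorem 2.3. Then $b(\omega_J)\ge b(\omega_1)\ge1-\delta$. For $J<1$, take a state of color 2. Then $b(\omega_J)\le b(\omega_1)\le\delta$.

The same two choices in (5.4) show that the right derivative of the concave function $J\mapsto f_J$ at $J=1$ is at most $-\frac12(1-\delta)\mathcal S^2$, while its left derivative is at least $-\frac12\delta\mathcal S^2$. Since $\delta<\frac12$, they differ. $\square$

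## 6. Concluding remarks

### 6.1 Dimer order and the spin liquid

The order found here concerns the axes of the spins. Their signs remain free to fluctuate: the conserved hexagon operators of [9] reverse spin components locally, which rules out magnetization at positive temperature.

In the picture of [10], the signs of the frozen dimers form a toric code. Theorem 2.3 establishes the dimer background of that picture and its flux constraint. It does not establish topological order at $T=0$, for which one would also have to show that the rare violations of the flux constraint are bound in pairs. Nor do we prove that each color carries only one ergodic state.

### 6.2 The range of parameters

We have not computed $\mathcal S_0$, and the value our proof gives will be large. Some restriction on $\mathcal S$ is to be expected in view of the solution at $\mathcal S=\frac12$. The small spins studied in [11] are not covered, and the spin-$\frac12$ plaquette orbital model, left open in [5], is not addressed either.

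The logarithm in (2.5) enters only through the crude entropy bound in Corollary 4.4. We expect the order to persist up to a temperature proportional to $\mathcal S$.

## References

[1] Z. Nussinov and J. van den Brink, Compass models: theory and physical motivations, *Rev. Mod. Phys.* **87** (2015) 1.

[2] J. Villain, R. Bidaux, J.-P. Carton and R. Conte, Order as an effect of disorder, *J. Physique* **41** (1980) 1263.

[3] E. F. Shender, Antiferromagnetic garnets with fluctuationally interacting sublattices, *Sov. Phys. JETP* **56** (1982) 178.

[4] M. Biskup, L. Chayes and Z. Nussinov, Orbital ordering in transition-metal compounds: I. The 120-degree model, *Commun. Math. Phys.* **255** (2005) 253.

[5] M. Biskup and R. Kotecký, True nature of long-range order in a plaquette orbital model, *J. Stat. Mech.* (2010) P11001.

[6] M. Biskup, L. Chayes and S. Starr, Quantum spin systems at positive temperature, *Commun. Math. Phys.* **269** (2007) 611.

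[7] A. Kitaev, Anyons in an exactly solved model and beyond, *Ann. Phys.* **321** (2006) 2.

[8] S. Chandra, K. Ramola and D. Dhar, Classical Heisenberg spins on a hexagonal lattice with Kitaev couplings, *Phys. Rev. E* **82** (2010) 031113.

[9] G. Baskaran, D. Sen and R. Shankar, Spin-S Kitaev model: classical ground states, order from disorder, and exact correlation functions, *Phys. Rev. B* **78** (2008) 115116.

[10] I. Rousochatzakis, Y. Sizyuk and N. B. Perkins, Quantum spin liquid in the semiclassical regime, *Nat. Commun.* **9** (2018) 1575.

[11] Topological and trivial valence-bond orders in higher-spin Kitaev models, preprint, arXiv:2511.07415.

[12] J. Fröhlich and E. H. Lieb, Phase transitions in anisotropic lattice spin systems, *Commun. Math. Phys.* **60** (1978) 233.

[13] M. Biskup and R. Kotecký, Forbidden gap argument for phase transitions proved by means of chessboard estimates, *Commun. Math. Phys.* **264** (2006) 631.

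[14] D. Hadas and R. Peled, Columnar order in random packings of 2×2 squares on the square lattice, arXiv:2206.01276.

[15] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics*, vols. 1 and 2, 2nd edn, Springer, 1987 and 1997.

[16] J. Rada and A. Tineo, Upper and lower bounds for the energy of bipartite graphs, *J. Math. Anal. Appl.* **289** (2004) 446.

[17] E. H. Lieb, The classical limit of quantum spin systems, *Commun. Math. Phys.* **31** (1973) 327.

[18] F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, *J. Stat. Phys.* **18** (1978) 335.

[19] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity. I, *Commun. Math. Phys.* **62** (1978) 1.

[20] H. Araki, On an inequality of Lieb and Thirring, *Lett. Math. Phys.* **19** (1990) 167.

[21] R. Bhatia, *Matrix Analysis*, Springer, 1997, Chapter IX.
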